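\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sm}{\mathcal{S}_\mu}
\newcommand{\El}{\mathcal{E}}

\title{\textbf{H\"older continuity of the velocity\\ in subsonic--sonic potential flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study weak solutions of the equation of steady compressible potential flow,
\[
\dv\big(\rho(|Du|^2)Du\big)=f\qquad\text{in }\Omega\subset\R^n,\quad n\ge2,
\]
whose speed $|Du|$ may reach, but not exceed, the speed of sound. Such solutions arise as limits of subsonic flows. Their regularity and the location of their sonic points have remained open. We prove that the velocity $Du$ is H\"older continuous in every dimension, with estimates independent of the distance from the sonic speed. This holds in the interior for $f$ in a Besov space of negative order and, for $f=0$, up to solid walls of class $C^{1,\beta}$. When $f=0$, we also show that the interior sonic set is a union of flat hypersurfaces orthogonal to the flow. The starting point is a weighted second-order estimate of the kind used in \cite{Amb} for widely degenerate parabolic equations.
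\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, with $n\ge2$. This paper concerns weak solutions of
\begin{equation}\label{eq:main}
\dv\big(\rho(|Du|^2)Du\big)=f,\qquad |Du|\le1\qquad\text{in }\Omega .
\end{equation}
The function $\rho$ is smooth and positive in a neighbourhood of $[0,1]$, and $g(s):=s\rho(s^2)$ satisfies
\begin{equation}\label{eq:g}
g'>0\ \text{ on }[0,1),\qquad g'(1)=0,\qquad g''(1)<0 .
\end{equation}

Equation \eqref{eq:main} describes a steady irrotational flow of gas with velocity $Du$, density $\rho$ and mass source $f$. For a polytropic gas with adiabatic exponent $\gamma>1$, Bernoulli's law gives $\rho(s^2)=\big(\frac{\gamma+1}{2}-\frac{\gamma-1}{2}s^2\big)^{1/(\gamma-1)}$, and \eqref{eq:g} holds. The flow is subsonic where $|Du|<1$ and sonic where $|Du|=1$.

The linearized operator has the eigenvalue $g'(|Du|)$ in the direction of the flow and the eigenvalue $\rho$ in the orthogonal directions. Ellipticity is therefore lost on the whole unit sphere, which is the boundary of the set of admissible velocities.

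Let us recall what is known. Smooth subsonic flows past an obstacle exist as long as the speed at infinity is below a critical value. This is due to Shiffman \cite{Shi} and Bers \cite{Bers} in the plane, and to Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO} in higher dimensions. As the critical value is approached, the maximal speed tends to $1$ and the classical H\"older estimates degenerate. By compensated compactness, the velocities still converge almost everywhere, along a subsequence, to a weak solution of \eqref{eq:main}. This was proved by Chen, Dafermos, Slemrod and Wang \cite{CDSW} and by Xie and Xin \cite{XX} for $n=2$, and by Huang, Wang and Wang \cite{HWW} in general; see also \cite{CHW}. That method leaves two questions open, as pointed out for instance in \cite{WX2}: how regular are these subsonic--sonic flows, and where are their sonic points?

There are partial answers in the plane. The sonic set of a planar flow that is \emph{assumed} to be smooth was studied by Gilbarg and Shiffman \cite{GS} and by Wang and Xin \cite{WX1}. Regular subsonic--sonic flows in certain planar nozzles were constructed in \cite{WX2}. Interior continuity of $Du$ for $n=2$ and $f=0$ follows from the general theory of De Silva and Savin \cite{DS}, which has recently been extended in \cite{LL,LT}. These methods are two-dimensional. In higher dimensions, strict monotonicity alone does not force a Lipschitz solution to be $C^1$, by an example of Mooney \cite{Moo}. The continuity theorems for very degenerate equations \cite{CF,BDGP,Str} control the gradient only outside a convex set containing the degeneracy set. For \eqref{eq:main}, such a set contains every admissible velocity. To our knowledge, even the interior continuity of $Du$ was unknown for $n\ge3$.

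We answer both questions in every dimension. Definitions are given in Sections \ref{sec:prel} and \ref{sec:spaces}.

\begin{thm}\label{thm:int}
There exists $\alpha_0=\alpha_0(n,\rho)\in(0,1)$ with the following property. Let $\beta\in(0,1)$ and $f\in B^{\beta-1}_{\infty,\infty,loc}(\Omega)$, and let $u$ be a weak solution of \eqref{eq:main}. Then
\[
Du\in C^{0,\alpha}_{loc}(\Omega,\R^n),\qquad \alpha:=\alpha_0\beta .
\]
For every ball $B_{2R}\Subset\Omega$, the $C^{0,\alpha}(B_R)$-norm of $Du$ is bounded in terms of $n$, $\rho$, $\beta$, $R$ and $\|f\|_{B^{\beta-1}_{\infty,\infty}(B_{2R})}$ only.
\end{thm}

\begin{rem}
The theorem covers $f\in L^q_{loc}(\Omega)$ with $q>n$. The Besov scale is the right one: if $Du\in C^{0,\beta}_{loc}$, then $f$ is the divergence of a $C^{0,\beta}_{loc}$ field, so that $f\in B^{\beta-1}_{\infty,\infty,loc}$. The function $u=u(x_1)$ given near $0$ by $g(u')=g(1)-|x_1|^\beta$ shows that $\alpha$ cannot exceed $\beta/2$. Our exponent $\alpha_0$ comes from a compactness argument and is not explicit.
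\end{rem}

The sonic speed is typically first reached on a wall, so the boundary estimate is the one needed for the sonic limit.

\begin{thm}\label{thm:bdry}
Let $\Gamma\subset\partial\Omega$ be a relatively open portion of class $C^{1,\beta}$, with $\beta\in(0,1)$. Let $u$ be a weak solution of \eqref{eq:main} with $f=0$ which satisfies the slip condition on $\Gamma$. Then $Du\in C^{0,\alpha}_{loc}(\Omega\cup\Gamma,\R^n)$ with $\alpha=\alpha_0\beta$. On each compact subset of $\Omega\cup\Gamma$, the H\"older norm of $Du$ is bounded independently of $u$.
\end{thm}

Since $Du$ is continuous, the sonic set $\{|Du|=1\}$ is well defined and relatively closed. Its structure is rigid.

\begin{thm}\label{thm:sonic}
Let $u$ be a weak solution of \eqref{eq:main} with $f=0$. Then $u$ is smooth in $\{|Du|<1\}$. If $x_0\in\Omega$ and $e:=Du(x_0)$ is a unit vector, then $Du\equiv e$ on the connected component of $\Omega\cap\{\langle x-x_0,e\rangle=0\}$ that contains $x_0$.
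\end{thm}

For the classical obstacle problem we obtain the following.

\begin{cor}\label{cor:obst}
Let $\Omega=\R^n\setminus K$ be connected, where $K$ is the closure of a bounded $C^{1,\beta}$ domain with outer normal $\mathbf n$. Call a \emph{flow} any weak solution of \eqref{eq:main} with $f=0$ and the slip condition on $\partial K$.
\begin{enumerate}
\item[(a)] Let $u^j$ be flows with $\max_{\partial K}|Du^j|\to1$. Then a subsequence of $Du^j$ converges, locally uniformly in $\overline\Omega$, to the velocity of a flow which is sonic at some point of $\partial K$.
\item[(b)] Suppose that $K$ is star-shaped, in the sense that $\langle x,\mathbf n\rangle\ge0$ on $\partial K$. Then every flow with $\limsup_{|x|\to\infty}|Du|<1$ is smooth and strictly subsonic in $\Omega$.
\end{enumerate}
\end{cor}

Our starting point is the method of Ambrosio \cite{Amb}, which builds on \cite{AGP,BS}. There, a regularized equation is differentiated and tested with the gradient times a weight $\Phi((|Du|-\lambda)_+)$. This gives a Sobolev bound for a nonlinear function of $Du$ that ignores the ball $\{|\xi|\le\lambda\}$. The datum is handled by duality in Besov spaces, and the result is transferred to $u$ by comparison. We keep this scheme, but we let the centre and the radius of the ball vary. The weighted estimate then becomes an inequality of De Giorgi type that is insensitive to the sonic degeneracy (Proposition \ref{prop:eps}).

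Combined with a standard dimension estimate, this would give continuity of $Du$ outside a set of zero $\mathcal H^{n-2}$-measure. The new step is to remove that set. We show that a sonic velocity $e$ propagates along the hyperplane orthogonal to $e$. Two different sonic velocities at nearby points would then produce two hyperplanes which meet in a set of positive $\mathcal H^{n-2}$-measure, and this is impossible. Hence at small scales at most one sonic direction is present. The H\"older rate follows from an iteration on flat ellipsoids, in which the level sets of $u$ are compared with harmonic graphs.

Several other ideas are borrowed. The modification of the equation near the sonic speed goes back to Shiffman \cite{Shi}. Cutting the range of the gradient with half-spaces is the technique of \cite{DS,CF}. The alternative in an intrinsic geometry follows DiBenedetto \cite{DiB}, and the harmonic approximation is modelled on De Giorgi's theory of minimal surfaces. The $W^{1,2}$-regularity of the flux for equations with Lipschitz structure is known; see \cite{CM}.

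\subsection{Plan of the paper}
Section \ref{sec:prel} contains the notation, the regularized vector fields and two lemmas of De Giorgi type. Section \ref{sec:spaces} contains the duality estimate for the datum. In Section \ref{sec:reg} we prove the uniform estimates for the regularized equation, the main one being Proposition \ref{prop:holder}. Theorems \ref{thm:int} and \ref{thm:bdry} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:sonic} and Corollary \ref{cor:obst} in Section \ref{sec:sonic}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and essential definitions}
Positive constants $c$ and $C$ depend only on $n$ and $\rho$, unless stated otherwise. We write $B_r(x)$ for open balls and omit the centre when it is the origin or is clear from the context. Subscripts on a function $v$ denote partial derivatives, and $x=(x_1,x')$. We put $A(\xi):=\rho(|\xi|^2)\xi$ for $|\xi|\le1$.

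\begin{defn}
A \emph{weak solution} of \eqref{eq:main} is a locally Lipschitz function $u$ such that $|Du|\le1$ a.e.\ and $\dv A(Du)=f$ in the sense of distributions. When $f=0$, we say that $u$ satisfies the \emph{slip condition} on $\Gamma\subset\partial\Omega$ if $\int_\Omega\langle A(Du),D\varphi\rangle\,dx=0$ for every Lipschitz function $\varphi$ vanishing outside a compact subset of $\Omega\cup\Gamma$.
\end{defn}

We say that $\Gamma$ is of class $C^{1,\beta}$ if, near each of its points, $\Omega$ is the region above the graph of a $C^{1,\beta}$ function in suitable orthonormal coordinates.

\subsection{Algebraic inequalities}
Fix $\chi\in C^\infty([0,\infty))$ with $\chi=g'$ on $[0,1]$, $\chi<0$ on $(1,\infty)$ and $\chi=-1$ on $[2,\infty)$. For $\eps\in[0,1]$ set
\[
g_\eps(s):=\int_0^s\sqrt{\chi(t)^2+\eps^2}\,dt,\qquad A_\eps(\xi):=g_\eps(|\xi|)\frac{\xi}{|\xi|}.
\]
Then $A_0$ is a Lipschitz extension of $A$ to $\R^n$, and $|A_\eps(\xi)-A_0(\xi)|\le\eps|\xi|$. For $\eps>0$, the field $A_\eps$ is smooth and is the gradient of a uniformly convex function. With $s=|\xi|$ and $\nu=\xi/|\xi|$,
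\begin{equation}\label{eq:DA}
DA_\eps(\xi)=g_\eps'(s)\,\nu\otimes\nu+\frac{g_\eps(s)}{s}\,(I-\nu\otimes\nu).
\end{equation}
By \eqref{eq:g}, the function $\chi$ has a simple zero at $s=1$ and no other zero. Hence
\begin{equation}\label{eq:gbounds}
c\le\frac{g_\eps'(s)}{\min\{|1-s|,1\}+\eps}\le C,\qquad c\le\frac{g_\eps(s)}{s}\le C,\qquad |g_\eps''(s)|\le C .
\end{equation}

\begin{lem}\label{lem:mono}
Let $m(d):=\min\{d^2,d^3\}$. For all $\xi,\tilde\xi\in\R^n$,
\[
\langle A_\eps(\xi)-A_\eps(\tilde\xi),\xi-\tilde\xi\rangle\ge c\,m(|\xi-\tilde\xi|).
\]
In particular, $|A_\eps(\xi)-A_\eps(\tilde\xi)|\ge c\min\{|\xi-\tilde\xi|,|\xi-\tilde\xi|^2\}$.
\end{lem}

\begin{proof}
Write $\xi=s\nu$ and $\tilde\xi=t\tilde\nu$ with unit vectors $\nu,\tilde\nu$. The left-hand side equals
\[
(g_\eps(s)-g_\eps(t))(s-t)+\tfrac12\big(g_\eps(s)t+g_\eps(t)s\big)|\nu-\tilde\nu|^2 .
\]
By \eqref{eq:gbounds}, this is at least $c\,m(|s-t|)+c\,st|\nu-\tilde\nu|^2$. Since $|\xi-\tilde\xi|^2=(s-t)^2+st|\nu-\tilde\nu|^2$, the claim follows.
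\end{proof}

\subsection{Two lemmas of De Giorgi type}
Put $R_j:=\frac12+2^{-j-1}$ for $j\ge0$. Fix $\zeta_j\in C_0^\infty(B_{R_j})$ with $0\le\zeta_j\le1$, $\zeta_j=1$ on $B_{R_{j+1}}$ and $|D\zeta_j|\le2^{j+3}$.

\begin{lem}\label{lem:DG}
Let $\Lambda,b>1$ and let $E_j\subset B_{R_j}$ be measurable sets. Suppose that for each $j$ there is a Lipschitz function $\varphi_j$, compactly supported in $B_{R_j}$ and vanishing outside $E_j$, such that
\[
\varphi_j\ge1\ \text{ on }E_{j+1},\qquad \int|D\varphi_j|^2\,dx\le\Lambda b^j|E_j| .
\]
If $|E_0|\le c(n,b)\Lambda^{-n/2}$, then $|E_j|\to0$.
\end{lem}

\begin{proof}
The Sobolev and H\"older inequalities give
\[
|E_{j+1}|\le\int\varphi_j^2\,dx\le C(n)|E_j|^{2/n}\int|D\varphi_j|^2\,dx\le C(n)\Lambda b^j|E_j|^{1+2/n}.
\]
Now apply the lemma on fast geometric convergence \cite[Chapter I, Lemma 4.1]{DiB}.
\end{proof}

\begin{lem}\label{lem:alt}
Let $Y$ be a smooth solution of $\dv(aDY)=0$ in $B_1$, with $0\le Y\le1$. Assume that $a$ is symmetric, that $0\le a\le\Lambda I$ in $B_1$, and that $a\ge\Lambda^{-1}I$ on $\{Y\ge\frac14\}$. Then there is $\eta_1=\eta_1(n,\Lambda)\in(0,1)$ such that
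\[
\text{either}\quad Y\ge\tfrac14\ \text{ in }B_{1/2},\qquad\text{or}\quad Y\le1-\eta_1\ \text{ in }B_{1/2}.
\]
\end{lem}

\begin{proof}
Let $k_j:=\frac14+2^{-j-2}$, $E_j:=\{Y<k_j\}\cap B_{R_j}$ and $\varphi_j:=\zeta_j\min\{2^{j+3}(k_j-Y)_+,1\}$. Test the equation with $(k_j-Y)_+\zeta_j^2$ and use the lower bound for $a$ on $\{k_{j+1}<Y<k_j\}$. This gives $\int|D\varphi_j|^2dx\le C(n,\Lambda)16^j|E_j|$. By Lemma \ref{lem:DG}, there is $c_1(n,\Lambda)>0$ such that the first alternative holds if $|E_0|\le c_1$.

Suppose that $|E_0|>c_1$. The function $\min\{1-Y,\frac12\}$ is a non-negative supersolution. Its gradient vanishes a.e.\ on $\{Y\le\frac12\}$, so there we may replace $a$ by $I$, which makes the equation uniformly elliptic. The function equals $\frac12$ on $E_0$, and half of the measure of $E_0$ lies in a ball $B_{1-c_2}$ with $c_2=c_2(n,\Lambda)$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives the second alternative.
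\end{proof}

\section{Functional spaces}\label{sec:spaces}

Let $\beta\in(0,1)$. The Besov space $B^{1-\beta}_{1,1}(\R^n)$ has the equivalent norm
\[
\|\varphi\|_{L^1}+\int_{\R^n}\frac{\|\varphi(\cdot+h)-\varphi\|_{L^1}}{|h|^{n+1-\beta}}\,dh ,
\]
and its dual is $B^{\beta-1}_{\infty,\infty}(\R^n)$; see \cite[Sections 2.5.12 and 2.11.2]{Tri}. The latter space contains $L^{n/(1-\beta)}(\R^n)$ and the first derivatives of bounded $C^{0,\beta}$ functions. On a ball it is defined by restriction, with the quotient norm. We write $f\in B^{\beta-1}_{\infty,\infty,loc}(\Omega)$ if $f$ belongs to it on every ball compactly contained in $\Omega$. As in \cite{Amb}, the datum enters only through a duality estimate.

\begin{lem}\label{lem:dual}
Let $B_r$ be a ball with $r\le1$, contained in a ball $B$. For every $\varphi\in C_0^\infty(B_r)$,
\[
|\langle f,\varphi\rangle|\le C(n,\beta)\,r^\beta\,\|f\|_{B^{\beta-1}_{\infty,\infty}(B)}\|D\varphi\|_{L^1}.
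\]
\end{lem}

\begin{proof}
Poincar\'e's inequality gives $\|\varphi\|_{L^1}\le Cr\|D\varphi\|_{L^1}$. Hence
\[
\|\varphi(\cdot+h)-\varphi\|_{L^1}\le C\min\{|h|,r\}\|D\varphi\|_{L^1}.
\]
Integrating in $h$, we find $\|\varphi\|_{B^{1-\beta}_{1,1}}\le C(n,\beta)r^\beta\|D\varphi\|_{L^1}$. The claim follows by duality.
\end{proof}

\section{The regularization}\label{sec:reg}

In this section $0<\eps\le1$, and $v\in W^{1,2}_{loc}$ is a weak solution of
\begin{equation}\label{eq:reg}
\dv A_\eps(Dv)=0 .
\end{equation}
This equation is uniformly elliptic for fixed $\eps$, so $v$ is smooth. We write
\[
\sigma:=A_\eps(Dv),\qquad a:=DA_\eps(Dv),\qquad s:=|Dv|,\qquad \nu:=Dv/|Dv| ,
\]
where $\nu$ is any unit vector at points where $Dv=0$. Every directional derivative of $v$ solves the linearized equation:
\begin{equation}\label{eq:lin}
\dv(aDv_k)=0 .
\end{equation}
Equation \eqref{eq:reg} is invariant under rigid motions and under the scaling $v\mapsto v(r\,\cdot)/r$. No constant below depends on $\eps$.

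\subsection{Weighted and comparison estimates}

\begin{prop}[\textbf{Weighted Sobolev estimate}]\label{prop:weight}
Let $\xi\in\R^n$, and let $\Phi:[0,\infty)\to[0,\infty)$ be Lipschitz and non-decreasing. For every cut-off function $\zeta$,
\begin{equation}\label{eq:weight}
\int\Phi(|Dv-\xi|)\,|D\sigma|^2\zeta^2\,dx\le C\int\Phi(|Dv-\xi|)\,|Dv-\xi|^2|D\zeta|^2\,dx .
\end{equation}
\end{prop}

\begin{proof}
Let $P:=|Dv-\xi|$ and $Q:=\sum_k\langle aDv_k,Dv_k\rangle$. Test \eqref{eq:lin} with $(v_k-\xi_k)\Phi(P)\zeta^2$ and sum over $k$. The term containing $\Phi'$ is $\int\Phi'(P)P\langle aDP,DP\rangle\zeta^2dx\ge0$. Dropping it and using Young's inequality, we get
\[
\int\Phi(P)\,Q\,\zeta^2\,dx\le4\int\Phi(P)P^2\langle aD\zeta,D\zeta\rangle\,dx .
\]
Since $0\le a\le CI$, we have $|D\sigma|^2=\sum_k|aDv_k|^2\le CQ$.
\end{proof}

\begin{prop}[\textbf{From measure to pointwise bounds}]\label{prop:eps}
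Let $|Dv|\le L$ in $B_r$, and let $|\xi|\le L$, $\lambda\ge0$ and $h\in(0,1]$. There is $c_*=c_*(n,\rho,L)>0$ such that
\[
\big|\{|Dv-\xi|>\lambda\}\cap B_r\big|\le c_*h^{2n}r^n\quad\Longrightarrow\quad |Dv-\xi|\le\lambda+h\ \text{ in }B_{r/2}.
\]
\end{prop}

\begin{proof}
We may assume that $r=1$. Set
\[
\lambda_j:=\lambda+h(1-2^{-j}),\qquad \lambda_j':=\tfrac12(\lambda_j+\lambda_{j+1}),\qquad E_j:=\{|Dv-\xi|>\lambda_j\}\cap B_{R_j}.
\]
Consider the following nonlinear function of the gradient:
\[
\psi_j:=\operatorname{dist}\Big(\sigma,\,A_\eps\big(\overline{B_{\lambda_j'}(\xi)}\big)\Big).
\]
It vanishes where $|Dv-\xi|\le\lambda_j'$, it is bounded by $C(L)$, and $|D\psi_j|\le|D\sigma|$. By Lemma \ref{lem:mono}, $\psi_j\ge c\,h^24^{-j}$ on $E_{j+1}$.

Apply \eqref{eq:weight} with a weight $\Phi$ equal to $0$ on $[0,\lambda_j]$ and to $1$ on $[\lambda_j',\infty)$. This gives $\int|D(\psi_j\zeta_j)|^2dx\le C(L)4^j|E_j|$. Hence Lemma \ref{lem:DG} applies to $\varphi_j:=Ch^{-2}4^j\psi_j\zeta_j$, with $b=64$ and $\Lambda=C(L)h^{-4}$.
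\end{proof}

We now introduce the two classes of functions that will be compared.

\begin{defn}
For $0<\mu\le\frac1{10}$ and an open set $U$, let $\Sm(U)$ be the set of functions $v$ that solve \eqref{eq:reg} in $U$ for some $\eps\in(0,\mu]$ and satisfy $|Dv|\le1+\mu$.

A Lipschitz function $u$ is an \emph{$\eps$-approximate solution} in $B_r$ if $|Du|\le1+\eps$ and
\begin{equation}\label{eq:approx}
\Big|\int_{B_r}\langle A_0(Du),D\varphi\rangle\,dx\Big|\le\eps\int_{B_r}|D\varphi|\,dx\qquad\text{for all }\varphi\in C_0^\infty(B_r).
\end{equation}
\end{defn}

\begin{prop}[\textbf{Comparison estimate}]\label{prop:comp}
There exist $\eps_0,C_0>0$ with the following property. Let $u$ be an $\eps$-approximate solution in $B_r$ with $0<\eps\le\eps_0$, and let $v\in u+W_0^{1,2}(B_r)$ solve \eqref{eq:reg}. Then
\[
\fint_{B_r}|Du-Dv|\,dx\le C\eps^{1/3}\qquad\text{and}\qquad v\in\Sm(B_{r/4}),\quad \mu:=C_0\,\eps^{1/(6n+3)}.
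\]
\end{prop}

\begin{proof}
The function $v$ exists by the direct method. Let $d:=|Du-Dv|$. We test \eqref{eq:reg} and, by density, \eqref{eq:approx} with $u-v$. Lemma \ref{lem:mono} gives
\[
c\fint_{B_r}m(d)\,dx\le\fint_{B_r}\langle A_\eps(Du),Du-Dv\rangle\,dx\le3\eps\fint_{B_r}d\,dx .
\]
Since $m(d)=d^2$ for $d\ge1$, absorption yields $\fint m(d)\,dx\le C\eps$. As $d\le\eps^{1/3}+\eps^{-2/3}m(d)$, the first claim follows. We also obtain $\fint|Dv|^2dx\le C$.

By \eqref{eq:gbounds}, the matrix $a$ is uniformly elliptic on $\{|Dv|>2\}$. So, for each unit vector $e$, the function $(\langle Dv,e\rangle-2)_+$ is a subsolution of a uniformly elliptic equation. By \cite[Theorem 8.17]{GT}, we have $|Dv|\le L$ in $B_{r/2}$, with $L=L(n,\rho)$.

Take $C_0\ge4$, so that $\eps\le\mu/4$. Then $\{|Dv|>1+\frac\mu2\}\subset\{d>\frac\mu4\}$, and this set has measure at most $C\eps^{1/3}\mu^{-1}r^n=CC_0^{-2n-1}\mu^{2n}r^n$. Fix $C_0$ large, and then $\eps_0$ so small that $\mu\le\frac1{10}$. Proposition \ref{prop:eps}, applied in $B_{r/2}$ with $\xi=0$, $\lambda=1+\frac\mu2$ and $h=\frac\mu2$, gives $|Dv|\le1+\mu$ in $B_{r/4}$.
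\end{proof}

\subsection{Propagation of the sonic state}

For $v\in\Sm$ and a unit vector $e$, we define
\begin{equation}\label{eq:W}
w:=1+2\mu-|Dv|,\qquad W_e:=1+2\mu-\langle Dv,e\rangle=w+\tfrac12\,s\,|\nu-e|^2 .
\end{equation}
Thus $w$ measures the distance from the sonic speed, and $W_e$ measures the distance from the sonic velocity $e$. The function $W_e$ solves \eqref{eq:lin}. From the definitions and \eqref{eq:gbounds},
\begin{gather}
\mu\le w\le W_e\le3,\qquad |Dv-e|^2\le4\mu^2+2W_e\le3W_e,\label{eq:Wb}\\
g_\eps'(s)\le Cw\ \text{ everywhere},\qquad g_\eps'(s)\ge cw\ \text{ where }w\ge4\mu .\label{eq:gw}
\end{gather}

The next lemma is a quantitative strong maximum principle along hyperplanes.

\begin{lem}\label{lem:hopf}
For all $k,\theta\in(0,1)$ there is $\delta=\delta(n,\rho,k,\theta)>0$ such that the following holds. If $v\in\Sm(B_2(y))$ and $W_e\ge k$ in $B_\theta(y)$, then
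\[
W_e(x)\ge\delta\qquad\text{for all }x\in B_1(y)\text{ with }|\langle x-y,e\rangle|\le\delta .
\]
\end{lem}

\begin{proof}
We may assume that $y=0$ and $e=e_1$. Define
\[
Z:=(2+2\mu)^2-|Dv+e|^2=(1+2\mu+s)\,w+2W_e ,
\]
so that $2W_e\le Z\le5W_e$. Repeated indices are summed in this proof.

\emph{Step 1: a differential inequality.} We work in the open set $\{Z<\frac1{10}\}$, where $s\ge\frac12$ and $\langle\nu,e\rangle\ge\frac12$. Let
\[
\kappa(s):=\frac{s\,g_\eps'(s)}{g_\eps(s)},\qquad \mathsf b:=I-(1-\kappa(s))\,\nu\otimes\nu .
\]
By \eqref{eq:gbounds}, \eqref{eq:W} and \eqref{eq:gw}, we have $0<\kappa\le CZ$, $|\kappa'|\le C$ and
\begin{equation}\label{eq:bclose}
|\mathsf b-(I-e\otimes e)|\le C\sqrt Z .
\end{equation}
Put $v_{\nu\nu}:=\langle D^2v\,\nu,\nu\rangle$ and $\mathsf t:=D^2v\,\nu-v_{\nu\nu}\nu$. Equation \eqref{eq:reg} reads $\mathsf b_{ij}v_{ij}=0$. Differentiating it, we get
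\[
\mathsf b_{ij}v_{lij}+\langle\mathsf d,Dv_l\rangle=0,\qquad \mathsf d:=\kappa'(s)\,v_{\nu\nu}\,\nu-\frac{2(1-\kappa)}{s}\,\mathsf t .
\]
Since $\mathsf b\ge I-\nu\otimes\nu$, it follows that
\[
\mathsf b_{ij}Z_{ij}=-2\,\mathsf b_{ij}v_{li}v_{lj}-\langle\mathsf d,DZ\rangle\le-2|\mathsf t|^2+|\mathsf d||DZ| .
\]
The derivative $v_{\nu\nu}$ is not controlled by the negative term, but it can be read off from $DZ$:
\[
\langle DZ,\nu\rangle=-2\big(s+\langle e,\nu\rangle\big)v_{\nu\nu}-2\langle e,\mathsf t\rangle .
\]
Hence $|v_{\nu\nu}|\le|DZ|+|\mathsf t|$, and so $|\mathsf d|\le C(|DZ|+|\mathsf t|)$. Young's inequality now gives
\begin{equation}\label{eq:Zineq}
\mathsf b_{ij}Z_{ij}\le C|DZ|^2\qquad\text{in }\{Z<\tfrac1{10}\}.
\end{equation}

\emph{Step 2: a barrier.} Let $\ell:=\theta/4$ and $N:=2n/\theta^2$. For $0<\tau\le\min\{k,\frac1{10}\}$, define
\[
\phi(x):=|x'|^2+\frac{x_1^2}{\ell^2},\qquad \Psi:=\tau\big(\exp(-N\phi)-\exp(-9N/4)\big).
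\]
Suppose that $Z-\Psi$ has a negative minimum over the set $\{\phi\le\frac94\}\subset B_2$, attained at $\bar x$. Then $Z(\bar x)<\tau$, and $\bar x$ is an interior point because $Z>0$. Moreover $\bar x\notin B_\theta$, since $Z\ge2k$ there. As $|\bar x_1|\le3\theta/8$, we have $|\bar x'|>\theta/2$.

At $\bar x$ we have $DZ=D\Psi$ and $D^2Z\ge D^2\Psi$. Therefore \eqref{eq:Zineq} implies
\[
N\langle\mathsf bD\phi,D\phi\rangle-\mathsf b_{ij}\phi_{ij}\le C\tau N|D\phi|^2\le C(\theta)\,\tau .
\]
By \eqref{eq:bclose}, the left-hand side is at least
\[
4N|\bar x'|^2-2(n-1)-C(\theta)\sqrt\tau\ge2-C(\theta)\sqrt\tau .
\]
This is a contradiction if $\tau$ is small in terms of $n$, $\rho$ and $\theta$. For such $\tau$ we have $Z\ge\Psi$ on $\{\phi\le\frac94\}$. Since $\phi\le2$ on $B_1\cap\{|x_1|\le\ell\}$, the lemma follows.
\end{proof}

We can now show that nearby points at which the flow is almost sonic have almost the same direction.

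\begin{lem}\label{lem:two}
For every $\eta>0$ there is $\delta\in(0,1)$ such that the following holds. If $v\in\Sm(B_3)$ and $x,\tilde x\in B_\delta$ satisfy $w(x)\le\delta$ and $w(\tilde x)\le\delta$, then $|\nu(x)-\nu(\tilde x)|\le\eta$.
\end{lem}

\begin{proof}
Suppose not. Then there are $v^j\in\mathcal S_{\mu_j}(B_3)$, points $x^j,\tilde x^j\to0$ and unit vectors $e\ne\tilde e$ such that
\begin{equation}\label{eq:contra}
W^j_e(x^j)\to0,\qquad W^j_{\tilde e}(\tilde x^j)\to0 .
\end{equation}
Let $d:=|e-\tilde e|$. By \eqref{eq:weight} with $\Phi\equiv1$, the fluxes $\sigma^j$ are bounded in $W^{1,2}(B_2)$. Along a subsequence they converge in $L^2(B_2)$ to some $\sigma^\infty\in W^{1,2}(B_2,\R^n)$.

Since $|D\sigma^\infty|^2$ is integrable, we have
\begin{equation}\label{eq:density}
\lim_{r\to0}r^{2-n}\int_{B_r(y)}|D\sigma^\infty|^2\,dx=0
\end{equation}
for $\mathcal H^{n-2}$-a.e.\ $y\in B_2$; see \cite[Section 2.4.3, Theorem 3]{EG}. The linear subspace orthogonal to both $e$ and $\tilde e$ has dimension at least $n-2$. Hence it contains a point $y\in B_{1/2}$ at which \eqref{eq:density} holds. (If $n=2$, take $y=0$.)

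By Lemma \ref{lem:mono} and Poincar\'e's inequality,
\[
\limsup_{j\to\infty}\fint_{B_r(y)}\fint_{B_r(y)}|Dv^j(x)-Dv^j(z)|^4\,dx\,dz\le Cr^{2-n}\int_{B_r(y)}|D\sigma^\infty|^2\,dx .
\]
Fix $r$ so small that the right-hand side is as small as we need in terms of $n$, $\rho$ and $d$. For large $j$, choose $\xi^j=Dv^j(z)$ at a point $z$ where the inner average does not exceed its mean. Chebyshev's inequality and Proposition \ref{prop:eps}, with $\lambda=h=d/16$, give $|Dv^j-\xi^j|\le d/8$ in $B_{r/2}(y)$.

The vector $\xi^j$ is at distance at least $d/2$ from $e$ or from $\tilde e$. By symmetry, we may assume that the first case occurs for infinitely many $j$. For those $j$ we have $|Dv^j-e|\ge d/4$ in $B_{r/2}(y)$, and so $W_e^j\ge d^2/48$ there by \eqref{eq:Wb}. Moreover, $x^j\in B_1(y)$ and $\langle x^j-y,e\rangle\to0$. By Lemma \ref{lem:hopf}, the numbers $W_e^j(x^j)$ stay away from zero. This contradicts \eqref{eq:contra}.
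\end{proof}

\begin{prop}[\textbf{Reduction to one sonic direction}]\label{prop:start}
For every $\omega_0\in(0,1)$ there are $r_0,\delta_0\in(0,1)$ such that the following holds. If $v\in\Sm(B_3)$ and $4\mu\le\delta_0$, then either $w\ge\delta_0$ in $B_{r_0}$, or $W_e\le\omega_0$ in $B_{r_0}$ for some unit vector $e$.
\end{prop}

\begin{proof}
Let $\delta_0\le\omega_0/10$ be given by Lemma \ref{lem:two} with $\eta^2=\omega_0/10$. If $w>\delta_0$ in $B_{\delta_0}$, there is nothing to prove. Otherwise choose $x\in B_{\delta_0}$ with $w(x)\le\delta_0$, and put $e:=\nu(x)$. By \eqref{eq:W}, every point of $B_{\delta_0}$ with $w\le\delta_0$ has $W_e\le\delta_0+\eta^2<\omega_0/4$. Using also \eqref{eq:gw}, we get
\begin{equation}\label{eq:ellip}
w>\delta_0\quad\text{and}\quad a\ge c\,\delta_0I\qquad\text{on }B_{\delta_0}\cap\{W_e\ge\omega_0/4\}.
\end{equation}

Let $M_j$ be the supremum of $W_e$ over $B_{2^{-j}\delta_0}$. As long as $M_j>\omega_0$, we can apply Lemma \ref{lem:alt} to $W_e/M_j$ in that ball, with $\Lambda=C/\delta_0$. In the first alternative, \eqref{eq:ellip} gives $w>\delta_0$ in $B_{2^{-j-1}\delta_0}$, and we stop. In the second, $M_{j+1}\le(1-\eta_1)M_j$. Since $M_0\le3$, the procedure ends after a number of steps bounded in terms of $n$, $\rho$ and $\omega_0$.
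\end{proof}

\subsection{Uniform H\"older estimate}

Near a sonic velocity $e$, the natural domains are ellipsoids flattened in the direction $e$. For $\omega\in(0,1)$, let $T$ be the linear map with $Te=\sqrt\omega\,e$ which is the identity on $e^\perp$. We set
\[
\El(r,\omega,e):=rT(B_1),\qquad\text{so that}\qquad B_{r\sqrt\omega}\subset\El(r,\omega,e)\subset B_r .
\]
We call $y:=T^{-1}x/r\in B_1$ the \emph{normalized variable}, and denote derivatives in $y$ by $\partial$. Equation \eqref{eq:lin} becomes
\begin{equation}\label{eq:lintilde}
\dv_y(\tilde a\,\partial v_k)=0,\qquad \tilde a:=T^{-1}aT^{-1}.
\end{equation}

\begin{lem}\label{lem:norm}
Let $v\in\Sm$ and $\omega\le\frac1{10}$. At points where $W_e\le2\omega$, we have $\tilde a\le CI$. If in addition $w\ge\omega/8\ge4\mu$, then $\tilde a\ge cI$.
\end{lem}

\begin{proof}
By \eqref{eq:W}, we have $|\nu-e|^2\le5\omega$. Hence the matrices $\omega I+(I-\nu\otimes\nu)$ and $\omega I+(I-e\otimes e)$ are comparable, and the second one is comparable to $T^2$. By \eqref{eq:DA} and \eqref{eq:gw}, the matrix $a$ is bounded above by a multiple of the first one. Under the additional assumption, it is also bounded below by a multiple of it.
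\end{proof}

The bound $W_e\le\omega$ allows the direction $\nu$ to oscillate by about $\sqrt\omega$. The next lemma improves this in a smaller ellipsoid. It needs no lower bound on $w$.

\begin{lem}\label{lem:tilt}
For every $\eta\in(0,1)$ there are $\theta\in(0,\frac14]$ and $\omega_*\in(0,\frac1{10}]$ such that the following holds. If $\omega\le\omega_*$, $v\in\Sm(\El(r,\omega,e))$ and $W_e\le\omega$ in $\El(r,\omega,e)$, then
\[
|\nu-\nu(0)|\le\eta\sqrt\omega\qquad\text{in }\El(\theta r,\omega,e).
\]
\end{lem}

\begin{proof}
Let $e=e_1$ and $\omega\le\frac1{10}$. We regard
\[
Y:=\frac{W_e}{\omega},\qquad q_k:=\frac{v_k}{\sqrt\omega\,v_1}\quad(k=2,\dots,n)
\]
as functions of $y\in B_1$, and put $q:=(q_2,\dots,q_n)$. By \eqref{eq:Wb}, we have $|v_1-1|\le\omega$, $0\le Y\le1$ and $|q|\le2$. By \eqref{eq:lintilde} and the symmetry of $\tilde a$,
\begin{equation}\label{eq:qeq}
\dv_y(\tilde a\,\partial Y)=0,\qquad \dv_y(v_1^2\,\tilde a\,\partial q_k)=0 .
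\end{equation}
Write $[\varphi]:=\langle\tilde a\,\partial\varphi,\partial\varphi\rangle^{1/2}$. Lemma \ref{lem:norm} gives $[\varphi]\le C|\partial\varphi|$.

\emph{Step 1: control of the degenerate derivative.} The vector $e_k-(v_k/v_1)e_1$ is bounded and orthogonal to $Dv$. By \eqref{eq:DA} and \eqref{eq:gbounds}, the matrix $a$ controls the derivative along it. In the normalized variable this means that
\[
|\partial_k\varphi-q_k\,\partial_1\varphi|\le C[\varphi]\qquad\text{for every smooth }\varphi .
\]
The symmetry of $D^2v$ gives $D_1(v_k/v_1)=\big(D_kv_1-(v_k/v_1)D_1v_1\big)/v_1$, that is,
\[
\partial_1q_k=-\frac{\omega}{v_1}\,(\partial_kY-q_k\,\partial_1Y).
\]
Consequently,
\begin{equation}\label{eq:qgrad}
|\partial_1q_k|\le C\omega[Y],\qquad |\partial q_k|\le C\big([q_k]+[Y]\big).
\end{equation}
For Lipschitz functions $\psi,\zeta$ with compact support and for $z=(\pm q_k-\lambda)_+$ with $\lambda\in\R$, the equations \eqref{eq:qeq} yield the Caccioppoli inequalities
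\begin{equation}\label{eq:cacc}
\int\psi^2[Y]^2\,dy\le4\int[\psi]^2\,dy,\qquad \int\zeta^2[z]^2\,dy\le C\int z^2|\partial\zeta|^2\,dy .
\end{equation}

\emph{Step 2: from measure to pointwise bounds.} We claim that for every $h\in(0,1)$ there is $c(h)>0$ such that, for all $\theta\le\frac14$ and $\bar q\in[-2,2]$,
\begin{equation}\label{eq:qeps}
\big|\{|q_k-\bar q|>h\}\cap B_{2\theta}\big|\le c(h)|B_{2\theta}|\quad\Longrightarrow\quad|q_k-\bar q|\le2h\ \text{ in }B_\theta .
\end{equation}
The inequalities \eqref{eq:qgrad} and \eqref{eq:cacc} are invariant under dilations, so we may replace $B_{2\theta}$ by $B_1$. Let
\[
z_j:=\big(\pm(q_k-\bar q)-h(2-2^{-j})\big)_+\le4,\qquad E_j:=\{z_j>0\}\cap B_{R_j}.
\]
Use \eqref{eq:qgrad}, and then \eqref{eq:cacc} with the weight $\psi=z_j\zeta_j$. We obtain
\[
\int\zeta_j^2|\partial(z_j^2)|^2\,dy\le C\int\zeta_j^2z_j^2\big([z_j]^2+[Y]^2\big)\,dy\le C\int z_j^2|\partial\zeta_j|^2\,dy\le C4^j|E_j| .
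\]
Now \eqref{eq:qeps} follows from Lemma \ref{lem:DG}, applied to $\varphi_j:=4^{j+1}h^{-2}z_j^2\zeta_j$ for each choice of the sign.

\emph{Step 3: harmonic approximation.} Consider any sequence of solutions as in the statement, with $\omega=\omega_j\to0$. By \eqref{eq:qgrad} and \eqref{eq:cacc}, the functions $q^j$ are bounded in $W^{1,2}(B_{3/4})$, and $\partial_1q^j\to0$ in $L^2(B_{3/4})$. Along a subsequence, they converge weakly in $W^{1,2}$ and strongly in $L^2$ to a function $q^\infty$ that does not depend on $y_1$.

Since $\eps\le\mu\le\omega$ and $|s-1|\le\omega$, formula \eqref{eq:DA} gives, for $i,l\ge2$,
\[
\tilde a_{il}=g(1)\,\delta_{il}+O(\omega),\qquad \tilde a_{1l}=-g(1)\,q_l+O(\omega),\qquad \tilde a_{11}=O(1).
\]
Passing to the limit in \eqref{eq:qeq}, we find that for every $\zeta\in C_0^\infty(B_{3/4})$,
\[
\sum_{l\ge2}\int\big(\partial_lq_k^\infty\,\partial_l\zeta-q_l^\infty\,\partial_lq_k^\infty\,\partial_1\zeta\big)\,dy=0 .
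\]
The terms containing $\partial_1\zeta$ integrate to zero, because $q^\infty$ does not depend on $y_1$. Thus $q^\infty$ is harmonic. Since $|q^\infty|\le2$, we get $|q^\infty-q^\infty(0)|\le C_1\theta$ in $B_{2\theta}$ for all $\theta\le\frac14$, with $C_1=C_1(n)$.

\emph{Step 4: conclusion.} Let $h:=\eta/(4\sqrt n)$, and fix $\theta\le\frac14$ with $C_1\theta\le h/2$. If no $\omega_*$ worked for this $\theta$, we could apply Step 3 to a sequence of counterexamples. For large $j$, the hypothesis of \eqref{eq:qeps} would hold for each $q_k^j$, with $\bar q=q_k^\infty(0)$. Hence $|q^j-q^j(0)|\le4h\sqrt n=\eta$ in $B_\theta$. But $\nu=(1,\sqrt\omega\,q)/\sqrt{1+\omega|q|^2}$, so $|\nu-\nu(0)|\le\sqrt\omega\,|q-q(0)|$. This is a contradiction.
\end{proof}

\begin{prop}[\textbf{Decay or non-degeneracy}]\label{prop:decay}
There are $\omega_0,\theta_0,\eta_0\in(0,1)$ with the following property. Let $32\mu\le\omega\le\omega_0$, let $v\in\Sm(\El(r,\omega,e))$, and suppose that $W_e\le\omega$ in $\El(r,\omega,e)$. Put $e':=\nu(0)$. Then $\El(\theta_0r,\omega,e')\subset\El(r,\omega,e)$, and in $\El(\theta_0r,\omega,e')$ one of the following holds:
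\begin{enumerate}
\item[(i)] $W_{e'}\le(1-\eta_0)\,\omega$;
\item[(ii)] $W_{e'}\le2\omega$ and $w\ge\omega/8$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda$ be the ellipticity constant provided by Lemma \ref{lem:norm}, and let $\eta_1=\eta_1(n,\Lambda)$ be as in Lemma \ref{lem:alt}. Apply Lemma \ref{lem:tilt} with $\eta^2:=\eta_1/8$, and put $\omega_0:=\omega_*$.

By \eqref{eq:W}, we have $|e'-e|\le2\sqrt\omega$. Hence $\El':=\El(\theta r/4,\omega,e')$ is contained in $\El(\theta r,\omega,e)$. In $\El'$ we have $w\le\omega$ and
\[
W_{e'}\le w+\eta^2\omega\le(1+\eta^2)\,\omega .
\]
Let $Y:=W_{e'}/((1+\eta^2)\omega)$. Where $Y\ge\frac14$, we have $w\ge\frac\omega4-\eta^2\omega\ge\frac\omega8$. By Lemma \ref{lem:norm}, the function $Y$ satisfies the assumptions of Lemma \ref{lem:alt} in the normalized variable of $\El'$. Set $\theta_0:=\theta/8$. The first alternative of that lemma gives (ii). The second gives (i) with $\eta_0:=\eta_1/2$.
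\end{proof}

\begin{prop}[\textbf{Uniform H\"older estimate}]\label{prop:holder}
There is $\bar\alpha=\bar\alpha(n,\rho)\in(0,1)$ such that every $v\in\Sm(B_3)$ satisfies
\begin{equation}\label{eq:holder}
|Dv(x)-Dv(0)|\le C\big(|x|^{\bar\alpha}+\sqrt\mu\,\big)\qquad\text{for all }x\in B_3 .
\end{equation}
\end{prop}

\begin{proof}
Take $\omega_0,\theta_0,\eta_0$ from Proposition \ref{prop:decay}, and then $r_0,\delta_0$ from Proposition \ref{prop:start}. Since $|Dv|\le2$, we may assume that $4\mu\le\delta_0$. If $w\ge\delta_0$ in $B_{r_0}$, then \eqref{eq:lin} is uniformly elliptic there. In that case \eqref{eq:holder} follows from De Giorgi's theorem \cite[Theorem 8.22]{GT}.

Otherwise $W_e\le\omega_0$ in $\El(r_0,\omega_0,e)$ for some $e$. Set
\[
\omega_j:=(1-\eta_0)^j\omega_0,\qquad r_j:=\theta_0^jr_0,\qquad \tau_j:=r_j\sqrt{\omega_j}.
\]
Both $\omega_j$ and $\tau_j$ are geometric sequences, so $\sqrt{\omega_j}\le C\tau_j^{\alpha'}$ for some $\alpha'=\alpha'(n,\rho)>0$. We apply Proposition \ref{prop:decay} repeatedly. We stop at the first index $J\ge0$ for which $\omega_J<32\mu$, or for which the application with $(r_J,\omega_J)$ does not give (i). For every $j\le J$ there is a unit vector $e^j$ with $W_{e^j}\le\omega_j$ in $\El(r_j,\omega_j,e^j)\supset B_{\tau_j}$. By \eqref{eq:Wb},
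\[
|Dv-Dv(0)|\le C\sqrt{\omega_j}\le C\tau_j^{\alpha'}\qquad\text{in }B_{\tau_j},\quad j\le J .
\]
This proves \eqref{eq:holder} for $|x|\ge\tau_{J+1}$, with any $\bar\alpha\le\alpha'$. If $\omega_J<32\mu$, it also proves \eqref{eq:holder} for $|x|<\tau_{J+1}$.

In the remaining case, (ii) holds in $\El(r_{J+1},\omega_J,\nu(0))$. By Lemma \ref{lem:norm}, equation \eqref{eq:lintilde} is uniformly elliptic in the normalized variable of this ellipsoid. By \eqref{eq:Wb}, the oscillation of $Dv$ there is at most $C\sqrt{\omega_J}$. Since $|y|\le|x|/\tau_{J+1}$, De Giorgi's theorem gives $\alpha''=\alpha''(n,\rho)>0$ such that
\[
|Dv(x)-Dv(0)|\le C\sqrt{\omega_J}\Big(\frac{|x|}{\tau_{J+1}}\Big)^{\alpha''}\le C|x|^{\min\{\alpha',\alpha''\}}\qquad\text{for }|x|<\tau_{J+1}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:int} and \ref{thm:bdry}}\label{sec:proofs}

Both theorems follow from one estimate for approximate solutions.

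\begin{lem}\label{lem:camp}
There are $\eps_1,\alpha_1\in(0,1)$, depending only on $n$ and $\rho$, such that the following holds. If $u$ is an $\eps$-approximate solution in $B_r$ with $0<\eps\le\eps_1$, then
\[
\inf_{\xi\in\R^n}\fint_{B_{\vartheta r}}|Du-\xi|\,dx\le C\eps^{\alpha_1},\qquad \vartheta:=\eps^{1/(6n)}.
\]
\end{lem}

\begin{proof}
Choose $\eps_1\le\eps_0$ so that $\vartheta\le\frac14$. Let $v$ and $\mu$ be as in Proposition \ref{prop:comp}, and let $\xi$ be the value of $Dv$ at the centre of $B_r$. We apply Proposition \ref{prop:holder} to $v$ in $B_{r/4}$, after scaling. Together with Proposition \ref{prop:comp}, it gives
\[
\fint_{B_{\vartheta r}}|Du-\xi|\,dx\le C\big(\vartheta^{-n}\eps^{1/3}+\vartheta^{\bar\alpha}+\sqrt\mu\,\big).
\]
Each of the three terms is a constant times a positive power of $\eps$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:int}]
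Let $B_{2R}\Subset\Omega$, $x\in B_R$ and $r\le\min\{R,1\}$. By Lemma \ref{lem:dual}, $u$ is an $\eps$-approximate solution in $B_r(x)$ with
\[
\eps:=Mr^\beta,\qquad M:=1+C(n,\beta)\|f\|_{B^{\beta-1}_{\infty,\infty}(B_{2R})}.
\]
For $r$ so small that $\eps\le\eps_1$, put $\tau:=\eps^{1/(6n)}r$. Then $\tau\ge r^2$, so Lemma \ref{lem:camp} gives
\begin{equation}\label{eq:camp}
\inf_\xi\fint_{B_\tau(x)}|Du-\xi|\,dz\le CM^{\alpha_1}\tau^{\alpha_1\beta/2}.
\end{equation}
As $r$ varies, $\tau$ covers an interval $(0,\tau_0]$, where $\tau_0$ depends only on $n$, $\rho$, $\beta$, $R$ and $M$. Campanato's characterization of H\"older spaces proves the theorem with $\alpha_0:=\alpha_1/2$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:bdry}]
Let $x\in\Omega$ lie in a fixed compact subset of $\Omega\cup\Gamma$, and let $r$ be small. In this proof, $C$ and $M\ge1$ may also depend on that compact set and on $\Gamma$. Put $\eps:=Mr^\beta$ and $\tau:=\eps^{1/(6n)}r$. We claim that
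\begin{equation}\label{eq:campb}
\inf_\xi\ \tau^{-n}\int_{\Omega\cap B_\tau(x)}|Du-\xi|\,dz\le C\eps^{\alpha_1}.
\end{equation}
If $B_{2r}(x)\subset\Omega$, this follows from Lemma \ref{lem:camp}.

Otherwise there is $x_0\in\Gamma$ with $|x-x_0|\le2r$. After a rigid motion, $x_0=0$ and $\Omega$ is locally $\{x_1>\psi(x')\}$, where $\psi(0)=0$ and $|D\psi(x')|\le C|x'|^\beta$. The map $\Psi(y):=(y_1+\psi(y'),y')$ preserves volume, and $|D\Psi-I|\le Cr^\beta$ in $B_{6r}$. On $B^+:=B_{6r}\cap\{y_1>0\}$, the function $\tilde u:=u\circ\Psi$ satisfies
\[
|D\tilde u-(Du)\circ\Psi|\le Cr^\beta .
\]
Since $A_0$ is Lipschitz, the slip condition gives
\[
\Big|\int_{B^+}\langle A_0(D\tilde u),D\varphi\rangle\,dy\Big|\le Cr^\beta\int_{B^+}|D\varphi|\,dy\qquad\text{for all }\varphi\in C_0^\infty(B_{6r}).
\]
Extend $\tilde u$ evenly across $\{y_1=0\}$. We use the last inequality for both $\varphi(y)$ and $\varphi(-y_1,y')$, and recall that $A_0$ commutes with reflections. It follows that the extension is an $\eps$-approximate solution in $B_{6r}$, provided $M$ is large.

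For small $r$, the point $\bar y:=\Psi^{-1}(x)$ satisfies $B_{2r}(\bar y)\subset B_{6r}$ and $\Psi^{-1}(\Omega\cap B_\tau(x))\subset B_{2\tau}(\bar y)\cap B^+$. Lemma \ref{lem:camp}, applied in $B_{2r}(\bar y)$, now gives \eqref{eq:campb}.

As in \eqref{eq:camp}, we have $\eps^{\alpha_1}\le C\tau^{\alpha_0\beta}$. Since $\Omega$ is a Lipschitz domain near $\Gamma$, Campanato's theorem concludes the proof. None of the constants depends on $u$.
\end{proof}

\section{The sonic set: proof of Theorem \ref{thm:sonic}}\label{sec:sonic}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:sonic}]
By Theorem \ref{thm:int}, $Du$ is H\"older continuous. The equation is thus locally uniformly elliptic in the open set $\{|Du|<1\}$, and $u$ is smooth there by Schauder theory.

Let $\Sigma$ be the component in the statement. The set $\{x\in\Sigma:Du(x)=e\}$ is non-empty and relatively closed, so it suffices to show that it is relatively open. Let $\bar x$ belong to it, and fix $B_r=B_r(\bar x)\Subset\Omega$. Since $f=0$, the function $u$ is an $\eps$-approximate solution in $B_r$ for every $\eps>0$. Let $v^\eps$ be given by Proposition \ref{prop:comp}. As $\eps\to0$, we have $Dv^\eps\to Du$ in $L^1(B_r)$, and $v^\eps\in\mathcal S_{\mu(\eps)}(B_{r/4})$ with $\mu(\eps)\to0$. By Proposition \ref{prop:holder} and the continuity of $Du$, the convergence is locally uniform in $B_{r/4}$. In particular, $W_e^\eps(\bar x)\to0$.

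Suppose that $Du(y)\ne e$ at some $y\in\Sigma\cap B_{r/16}(\bar x)$. Then $1-\langle Du,e\rangle>0$ at $y$. Hence, for small $\eps$, the functions $W_e^\eps$ are bounded below by a fixed positive constant on a fixed ball around $y$. We apply Lemma \ref{lem:hopf} in $B_{r/8}(y)$, after scaling. Since $\langle\bar x-y,e\rangle=0$, it gives $W_e^\eps(\bar x)\ge\delta>0$ with $\delta$ independent of $\eps$. This is a contradiction.
\end{proof}

\begin{proof}[\bfseries Proof of Corollary \ref{cor:obst}]
Part (a) follows from Theorem \ref{thm:bdry} and the Arzel\`a--Ascoli theorem, since the weak formulation passes to the limit.

For part (b), note first that $A(Du)$ is continuous up to $\partial K$. The slip condition therefore holds pointwise: $\langle Du,\mathbf n\rangle=0$ on $\partial K$. Suppose that $e:=Du(x_0)$ is a unit vector for some $x_0\in\Omega$. Let $\Pi$ be the hyperplane through $x_0$ orthogonal to $e$, and let $\Sigma$ be the component of $\Omega\cap\Pi$ that contains $x_0$. By Theorems \ref{thm:bdry} and \ref{thm:sonic}, we have $Du=e$ on $\overline\Sigma$. The assumption at infinity then shows that $\Sigma$ is bounded.

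Write $x^\perp:=x-\langle x,e\rangle e$, and let $\bar x$ maximize $|x^\perp|$ over $\overline\Sigma$. Then $\bar x^\perp\ne0$ and $\bar x\in\partial K$. By the slip condition, $\mathbf n(\bar x)$ is orthogonal to $e$. Hence, near $\bar x$, the set $\Omega\cap\Pi$ is a connected $C^1$ domain in $\Pi$ with inner normal $\mathbf n(\bar x)$, and it coincides there with $\Sigma$. Maximality forces $\mathbf n(\bar x)=-\bar x^\perp/|\bar x^\perp|$. Thus $\langle\bar x,\mathbf n(\bar x)\rangle=-|\bar x^\perp|<0$, which contradicts the assumption on $K$. Therefore $|Du|<1$ in $\Omega$, and $u$ is smooth there by Theorem \ref{thm:sonic}.
\end{proof}

\end{document}
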